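\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amscd}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmfin}{Theorem \ref{thm:finite}}
\newtheorem*{thmring}{Theorem \ref{thm:ring}}
\newtheorem*{thmcup}{Theorem \ref{thm:cup}}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hq}{H_{\mathbb{Q}}}
\newcommand{\Hb}{\overline{H}}
\newcommand{\Hr}{\widetilde{H}}
\newcommand{\Hst}{H_{\mathrm{st}}}
\DeclareMathOperator{\Ker}{Ker}
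\DeclareMathOperator{\Aut}{Aut}

\title{The stable cohomology of the Johnson kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $k$-th integral homology group of the Johnson kernel of genus $g$ is finitely generated for $g\ge 4k+4$, and we determine its rational cohomology ring up to degree $n$ for $g\ge 18n+3$. The ring is the tensor product of an exterior algebra on Morita's secondary classes with the stable cohomology of the Lie algebra formed by the images of the second and higher Johnson homomorphisms. In particular, the secondary classes are stably non-trivial. In the same range, the quadratic relations found by Sakasai imply all relations among the classes given by the second Johnson homomorphism.
\end{abstract}

\maketitle

\section{Introduction}

Denote by $\M_g$ the mapping class group of a closed oriented surface $\Sigma_g$ of genus $g$, and by $\I_g$ the Torelli group, the kernel of its action on $H=H_1(\Sigma_g;\Z)$. The Dehn twists along separating curves generate the \emph{Johnson kernel} $\K_g$. By Johnson \cite{jo}, it fits into an extension
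\[1\longrightarrow \K_g\longrightarrow \I_g\xrightarrow{\ \tau_g(1)\ }(\wedge^3H)/H\longrightarrow 1,\]
where $\tau_g(1)$ is the first of the Johnson homomorphisms $\tau_g(w)$, $w\ge1$.

The homology of $\K_g$ is best understood in the two extreme degrees. Dimca--Papadima \cite{dp} proved that $H_1(\K_g;\Q)$ is finite dimensional for $g\ge4$. For $g\ge6$ it is $[0]+[2^2]+[31^2]$, by Dimca--Hain--Papadima \cite{dhp} and Morita--Sakasai--Suzuki \cite{mss}. Here Young diagrams stand for irreducible representations of $Sp(2g,\Q)$. By Ershov--He \cite{eh} and Church--Ershov--Putman \cite{cep}, the group $\K_g$ is even finitely generated for $g\ge4$. At the other end, $\K_g$ has cohomological dimension $2g-3$ \cite{bbm}, and $H_{2g-3}(\K_g;\Z)$ is not finitely generated \cite{ga1}.

Much less is known in between. Even the finite dimensionality of $H^2(\K_g;\Q)$ for large $g$ appears to have been open. The second Johnson homomorphism gives a subspace $[2^2]\subset H^1(\K_g;\Q)$, and hence cup product maps
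\[\cup^n:\wedge^n[2^2]\longrightarrow H^n(\K_g;\Q).\]
Sakasai \cite{sa} proved that, for $g\ge4$,
\begin{equation}\label{eq:sakasai}
\Ker\cup^2=[42]+[31^3]+[31]+[2^3]+[2].
\end{equation}

This paper determines the whole cohomology ring in a stable range. The first step is a finiteness theorem.

\begin{thmfin}
For $g\ge4k+4$, the abelian group $H_k(\K_g;\Z)$ is finitely generated, and $\I_g$ acts on it nilpotently.
\end{thmfin}

Let $\fm_g(w)$ be the rational image of $\tau_g(w)$, and consider the graded Lie algebra $\fn_g=\bigoplus_{w\ge2}\fm_g(w)$. We call $w$ the \emph{weight}. We will see that the weight $w$ part $H^k(\fn_g)_w$ of its cohomology vanishes for $6k<w\le g/3$. The \emph{stable cohomology} of $\fn_g$ is therefore defined to be the subalgebra
\[\Hst^\ast(\fn_g)=\bigoplus_{k}\ \bigoplus_{w\le 6k}H^k(\fn_g)_w .\]
In each degree it is computed by a finite dimensional part of the Chevalley--Eilenberg complex. Let $d_i\in H^{4i-3}(\K_g;\Q)$ be Morita's secondary characteristic classes \cite{mo2}.

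\begin{thmring}
For $n\ge1$ and $g\ge18n+3$, there is an isomorphism of rings in degrees $\le n$
\[H^\ast(\K_g;\Q)\cong \Hst^\ast(\fn_g)\otimes\wedge(d_1,d_2,d_3,\ldots).\]
\end{thmring}

Thus each $d_i$ is non-trivial in large genus, which answers \cite[Problem 6]{mo2}. We also obtain the extension of \eqref{eq:sakasai} to every degree.

\begin{thmcup}
For $n\ge2$ and $g\ge18n+3$,
\[\Ker\cup^n=\bigl([42]+[31^3]+[31]+[2^3]+[2]\bigr)\wedge\bigl(\wedge^{n-2}[2^2]\bigr).\]
\end{thmcup}

The corresponding theorems are proved for a surface with a base point or a boundary as well. A bound on $g$ that is linear in the degree is necessary in all three (Remark \ref{rem:sharp}), but we do not claim that our constants are optimal. Degree two is discussed in Section \ref{sec:two}, where we show that for a surface with a boundary there are classes which are not sums of cup products.

The proof has two independent parts. In Sections \ref{sec:tori} and \ref{sec:finite} we show that the homology of the Torelli group vanishes with coefficients in certain abelian local systems, by means of new highly acyclic complexes of tethered tori. This leads to Theorem \ref{thm:finite}. In Section \ref{sec:weights} we bound the weights of the Lie algebra cohomology by using trivalent graphs with two colors. Section \ref{sec:ring} combines the two. At each stage the surface with a boundary is treated first.

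We rely on Gaifullin's recent finiteness theorem for the Torelli group \cite{ga2}, which followed the work of Minahan--Putman \cite{mp} in degree two. We also use results of Hain \cite{hain}, Kupers--Randal-Williams \cite{krw1,krw2} and Naef--Willwacher \cite{nw}, all stated in Section \ref{sec:prelim}. Tethered tori were introduced by Hatcher--Vogtmann \cite{hv}, and subcomplexes defined by the vanishing of homology markings by Putman \cite{pu}. Commuting subgroups were used to study $\K_g$ in \cite{eh,cep}. The passage from a nilpotent action to a Lie algebra computation was carried out in degree one in \cite{dhp}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Mapping class groups and Johnson's homomorphisms}
As in \cite{sa}, the subscripts $g$, $(g,\ast)$ and $(g,1)$ refer to a closed surface, a surface with a base point, and a surface with one boundary component. A statement without subscripts applies to all three cases. There are extensions
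\begin{equation}\label{eq:birman}
1\to\Z\to\I_{g,1}\to\I_{g,\ast}\to1,\qquad 1\to\pi_1\Sigma_g\to\I_{g,\ast}\to\I_g\to1 .
\end{equation}
Put $U=\I/\K$ and let $\tau:\I\to U$ be the projection. For $g\ge3$, Johnson \cite{jo} showed that $U_{g,1}=U_{g,\ast}=\wedge^3H$ and $U_g=(\wedge^3H)/H$, and that $[\I,\I]$ has finite index in $\K$. The map $\tau$ is natural for inclusions of surfaces with one boundary component. We define $\fm=\bigoplus_{w\ge1}\fm(w)$, $\fn$ and $\Hst^\ast(\fn)$ in each case as in the introduction.

For a positively graded Lie algebra, $C^\ast(\,\cdot\,)$ denotes the Chevalley--Eilenberg algebra on its graded dual. We put
\[\Lambda=\wedge^\ast(U\otimes\Q)^\ast,\qquad P=\mathrm{Sym}^\ast(U\otimes\Q)^\ast .\]
The generators of $\Lambda$ have degree $1$, those of $P$ have degree $0$, and all have weight $1$.

\subsection{The Torelli Lie algebra}
Let $\ft=\bigoplus_{w\ge1}\ft(w)$ be the rational graded Lie algebra of the lower central series of $\I$, and put $\fk=\bigoplus_{w\ge2}\ft(w)$. Let $\mathcal L_g$ be the corresponding Lie algebra of $\pi_1\Sigma_g$. Its cohomology ring is $H^\ast(\Sigma_g;\Q)$.

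\begin{thm}[Hain \cite{hain}; see also {\cite[\S3.1]{krw2}}, {\cite[\S2]{sa}}]\label{thm:hain}
Let $g\ge6$.
\begin{enumerate}
\item The Malcev Lie algebra of $\I$ is isomorphic to the completion of $\ft$.
\item The Johnson homomorphisms induce a surjection $\ft\to\fm$. It is bijective in weight $1$ and has a one dimensional kernel in weight $2$.
\item There are exact sequences
\[0\to\Q\to\ft_{g,1}\to\ft_{g,\ast}\to0,\qquad 0\to\mathcal L_g\to\ft_{g,\ast}\to\ft_g\to0,\]
where $\Q$ is central of weight $2$. The same holds with $\fm$ in place of $\ft$.
\end{enumerate}
\end{thm}

\begin{thm}[Kupers--Randal-Williams \cite{krw2}; see also \cite{fnw}]\label{thm:koszul}
If $w\le g/3$ and $k\ne w$, then $H^k(\ft)_w=0$.
\end{thm}

Put $A=\bigoplus_kH^k(\ft)_k=\Lambda/(d\,\ft(2)^\ast)$. Theorem \ref{thm:koszul} says that the map $C^\ast(\ft)\to A$ which kills the generators of weight $\ge2$ is a quasi-isomorphism in weights $\le g/3$. Cup products give a ring homomorphism $A\to H^\ast(\I;\Q)$, which is injective in degrees $\le2$.

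\begin{thm}[Naef--Willwacher {\cite[Corollary 7]{nw}}]\label{thm:nw}
The map $\ft(w)\to\fm(w)$ is an isomorphism for $3\le w\le g/3$.
\end{thm}

The cited result concerns a surface with a boundary, and the other cases follow from Theorem \ref{thm:hain}(3). We use it only to pass from $\fk$ to $\fn$.

\subsection{Trivalent graphs}\label{subsec:graphs}
In this subsection the surface has a boundary, so that $(U\otimes\Q)^\ast=\wedge^3\Hq$, where $\Hq=H\otimes\Q$. Consider finite graphs with $m$ numbered univalent vertices, called legs, and $w$ trivalent vertices, of which $k$ are black and the rest are white. Loops, multiple edges and disconnected graphs are allowed. Placing the symplectic class on every edge gives an element of
\begin{equation}\label{eq:inv}
\bigl(\Lambda^k\otimes P^{w-k}\otimes\Hq^{\otimes m}\bigr)^{Sp},
\end{equation}
where $P^j$ is the space of homogeneous polynomials of degree $j$.

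To fix signs, we twist the permutation action on tensor powers of $\Hq$ by the sign character. The symplectic class and the elements of $\wedge^3\Hq$ then become symmetric tensors, black vertices commute, and white vertices anticommute. So the only orientation datum is an ordering of the white vertices, and an odd reordering changes the sign. If $3w+m\le2g$, the fundamental theorems of invariant theory identify \eqref{eq:inv} with the space spanned by isomorphism classes of graphs, subject only to this sign rule. An irreducible constituent of $\Lambda^k\otimes P^{w-k}$ occurs in $\Hq^{\otimes3w}$, so for $w\le g/3$ every constituent is detected by taking $m=3w$.

By the presentation of $A_{g,1}$ in \cite[\S3.2]{krw2}, replacing $\Lambda$ by $A_{g,1}$ in \eqref{eq:inv} imposes exactly the following relations.
\begin{itemize}
\item[(IH)] A graph is unchanged when an edge between two distinct black vertices is contracted and then expanded in another way.
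\item[($\Theta$)] A graph is zero if one of its components is a black theta graph.
\end{itemize}
Connected trivalent graphs with the same legs and the same first Betti number are related by IH moves. Let $\kappa_j\in A_{g,1}^{2j}$ be the class of any connected black graph with $2j$ vertices and no legs. Relation ($\Theta$) says that $\kappa_1=0$.

\subsection{The homology of the Torelli group}

\begin{thm}[Gaifullin {\cite[\S\S1.1, 1.3]{ga2}}, using \cite{krw1} for (2)]\label{thm:torelli}\
\begin{enumerate}
\item For $k\le g-2$, the group $H_k(\I;\Z)$ is finitely generated.
\item The map $A_{g,1}/(\kappa_3,\kappa_5,\kappa_7,\ldots)\to H^\ast(\I_{g,1};\Q)$ is an isomorphism in degrees $\le(g-4)/4$.
\end{enumerate}
\end{thm}

In \cite{ga2}, part (2) is a presentation by classes $\kappa_{e^j}(v_1\wedge\cdots\wedge v_m)$, subject to contraction formulas and $\kappa_{e^{2i}}=0$. Such a class corresponds to a connected black graph with first Betti number $j$ and $m$ legs, and the contraction formulas describe the gluing of legs. This gives the form above.

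\subsection{Morita's secondary classes}\label{subsec:secondary}
Let $e_j$ be the Miller--Morita--Mumford classes. Morita's extension of $\tau$ to $\M$ induces ring homomorphisms $\Lambda^{Sp}\to H^\ast(\M;\Q)$, compatible among the three cases. By \cite{km}, every $e_j$ is in the image for $\M_g$, and for $\M_{g,1}$ a connected graph with $2j$ vertices maps to a non-zero multiple of $e_j$.

Choose $c_i\in(\Lambda_g^{4i-2})^{Sp}$ mapping to $e_{2i-1}$, and use the same symbol for its pull-backs. The $e_j$ are algebraically independent in degrees $\le g/3$. Hence, for $4i-2\le g/3$, the image of $c_i$ in $A_{g,1}$ is a non-zero multiple of $\kappa_{2i-1}$.

The class $e_{2i-1}$ also has a cocycle pulled back from $Sp(2g,\Z)$. Its difference with the cocycle given by $c_i$ is the coboundary of a cochain, and the restriction of this cochain to $\K$ represents $d_i$ \cite{mo2}. In particular $c_i$ vanishes in $H^\ast(\I;\Q)$, and with a suitable sign
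\begin{equation}\label{eq:trans}
\delta d_i=\tau^\ast c_i\quad\text{in } H^{4i-2}(\I,\K;\Q).
\end{equation}
The class $d_1$ is the core of the Casson invariant. It factors through $\ft(2)$ and is non-zero on the kernel of $\ft(2)\to\fm(2)$ \cite{mo1,hain}. With Theorem \ref{thm:nw}, we get a homomorphism of Lie algebras
\begin{equation}\label{eq:kn}
\fk\longrightarrow\Q\times\fn,
\end{equation}
with first component $d_1$, which is bijective in weights $\le g/3$.

\section{Complexes of tethered tori}\label{sec:tori}

\subsection{Definitions and statement}
Let $S$ be a compact oriented surface with one boundary component, and let $I\subset\partial S$ be a non-empty finite union of disjoint open intervals. A \emph{tethered torus} is an orientation preserving embedding of $\Sigma_{1,1}$ in the interior of $S$, together with an arc in its complement joining a fixed point of $\partial\Sigma_{1,1}$ to $I$. Up to isotopy it is determined by its \emph{spine}, the embedded graph formed by the tether and two standard loops.

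Let $X(S)$ be the complex whose simplices are the sets of isotopy classes of tethered tori which can be made disjoint. We suppress $I$ from the notation. By \cite{hv} and \cite[Theorem D]{pu},
\begin{equation}\label{eq:hv}
\Hr_n(X(S))=0\quad\text{if $S$ has genus at least } 2n+3 .
\end{equation}
Reduced homology is integral, with $\Hr_{-1}(\emptyset)=\Z$.

For a simplex $\sigma$ with $s$ vertices, let $S_\sigma$ be the complement of an open regular neighborhood of its tethered tori, equipped with what remains of $I$. It has one boundary component, and its genus is smaller by $s$. A neighborhood of a tethered torus is cut off by an arc, so the usual facts on arc systems apply. The link of $\sigma$ is $X(S_\sigma)$, and the pointwise stabilizer of $\sigma$ is the mapping class group of $S_\sigma$. Finitely many vertices can be represented so that any two adjacent ones are disjoint.

Fix a prime $\ell$ and write $\Hb(\,\cdot\,)=H_1(\,\cdot\,;\F_\ell)$. Let $\nu:\Hb(S)\to\F_\ell^{\,r}$ and $\lambda:\Hb(S)\to\F_\ell$ be linear maps. Define full subcomplexes of $X(S)$ by the following conditions on a vertex $v$:
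\begin{align*}
X_\nu(S)&:\quad \nu|_{\Hb(v)}=0,\\
X^0_{\nu,\lambda}(S)&:\quad \nu|_{\Hb(v)}=0,\quad \lambda|_{\Hb(v)}=0,\\
X^1_{\nu,\lambda}(S)&:\quad \nu|_{\Hb(v)}=0,\quad \lambda|_{\Hb(v)}\ne0 .
\end{align*}
On subsurfaces we use the restrictions of $\nu$ and $\lambda$.

\begin{prop}\label{prop:acyclic}
Suppose that $S$ has genus $h\ge2n+r+3$.
\begin{enumerate}
\item $\Hr_n(X_\nu(S))=0$.
\item Suppose that $\Ker\nu=L^\perp$ for an isotropic subspace $L\subset\Hb(S)$, and that $\lambda|_L\ne0$. Then $\Hr_n(X^1_{\nu,\lambda}(S))=0$.
\end{enumerate}
\end{prop}

The complexes in (1) are those of \cite[Theorem E]{pu}, where a connectivity bound of slope $1/(r+2)$ is proved. We need (2), and we prove both parts by the same device.

\subsection{Pushing a hole}

\begin{lem}\label{lem:push}
Let $Y=X^\varepsilon_{\nu,\lambda}$ with $\varepsilon\in\{0,1\}$, and let $v$ be a vertex of $X_\nu(S)$. Assume that
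\begin{enumerate}
\item[(i)] $\lambda$ is non-zero on $\Ker\nu\cap\Hb(S_v)$;
\item[(ii)] $\Hr_{n-1}(Y(S_{\{u,v\}}))=0$ for every vertex $u$ of $Y(S_v)$.
\end{enumerate}
Then the map $\Hr_n(Y(S_v))\to\Hr_n(Y(S))$ is zero.
\end{lem}

\begin{proof}
Choose simple closed curves $a,b$ in the torus of $v$ which meet once, with $\lambda(b)=0$. This is possible because every line in $\F_\ell^2$ contains the reduction of a primitive vector. By (i) there is $\alpha\in H_1(S_v;\Z)$ with $\nu(\alpha)=0$ and $\lambda(a+\alpha)=\varepsilon$.

Let $N\subset S$ be the union of $S_v$, an annular neighborhood of $b$, and a band which joins them and misses $a$. One boundary component of $N$ is parallel to $b$. Collapse it to a point $x_0$, and call the resulting surface $\widehat N$. This is $S_v$ with a disk attached along an arc, and $\widehat N\setminus\{x_0\}$ is a subset of $S$. Since $\nu(b)=0$ and $\lambda(b)=0$, both maps descend to $\Hb(\widehat N)=\Hb(N)/\langle b\rangle$.

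Let $z$ be a reduced $n$-cycle of $Y(S_v)$. Represent its vertices $u$ by spines $\gamma_u\subset S_v$ in general position, adjacent ones being disjoint. Take a loop $x_t$, $0\le t\le1$, in the interior of $\widehat N$, based at $x_0$ and in the class $\pm\alpha$. We choose it transverse to the spines and away from their vertices and crossings. Take an isotopy $f_t$ of $\widehat N$, fixed on the boundary, such that $f_0=\mathrm{id}$, $f_t(x_t)=x_0$, and $f_1$ is the identity near $x_0$.

When $x_t$ lies on no spine, the graphs $f_t(\gamma_u)$ lie in $\widehat N\setminus\{x_0\}\subset S$. They are vertices of $Y(S)$, since $f_t$ acts trivially on $\Hb(\widehat N)$. So $z$ determines a cycle $z_t$ of $Y(S)$, with $z_0=z$.

We claim that the homology class of $z_t$ does not change when $x_t$ crosses a spine $\gamma_u$. Write $z=u\ast z'+z''$, where $u$ does not occur in $z''$ and $z'$ is a reduced $(n-1)$-cycle in the link of $u$. At the crossing only the image of $u$ changes, say from $u_-$ to $u_+$. Hence $z_t$ changes by $(u_+-u_-)\ast f_t(z')$.

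At the time of crossing, let $Q\subset\widehat N$ be the complement of a thin open regular neighborhood of $f_t(\gamma_u)$. It misses $x_0$, so it is a subsurface of $S$. It is disjoint from $u_\pm$ and contains the spines of $f_t(z')$. The map $f_t$ identifies $Y(Q)$ with $Y(S_{\{u,v\}})$. By (ii), $f_t(z')=\partial c$ for a chain $c$ of $Y(Q)$. The change in $z_t$ is then, up to sign, the boundary of $(u_+-u_-)\ast c$. This proves the claim.

Finally, $f_1$ extends by the identity to a homeomorphism $f$ of $S$, which pushes the hole of $N$ around a loop, and $z_1=f(z)$. The curve $a$ meets $N$ in a single arc joining the two boundary components. Thus $f_\ast b=b$ and, for the appropriate direction of the loop, $f_\ast a\equiv a+\alpha$ modulo $b$. It follows that $f(v)$ is a vertex of $Y(S)$. The cycle $f(z)$ lies in its link, so it is a boundary.
\end{proof}

\subsection{Proof of Proposition \ref{prop:acyclic}}
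Let $Y(S)$ be a full subcomplex of a complex $Z$. Call a simplex of $Z$ \emph{bad} if none of its vertices lies in $Y(S)$. Filter the augmented chain complex of $Z$ by the number of bad vertices. In the situations below, this gives a spectral sequence
\[E^1_{s,t}=\bigoplus_{\sigma\text{ bad},\ |\sigma|=s}\Hr_t(Y(S_\sigma))\ \Longrightarrow\ \Hr_{s+t}(Z),\]
where $|\sigma|$ is the number of vertices and $E^1_{0,t}=\Hr_t(Y(S))$. Therefore $\Hr_n(Y(S))=0$ provided that
\begin{enumerate}
\item[(a)] $\Hr_n(Z)=0$;
\item[(b)] $\Hr_{n+1-s}(Y(S_\sigma))=0$ for bad $\sigma$ with $|\sigma|=s\ge2$;
\item[(c)] $\Hr_n(Y(S_v))\to\Hr_n(Y(S))$ is zero for bad vertices $v$.
\end{enumerate}
In both parts we use induction on $n$, the case $n\le-2$ being trivial. This gives (b), since $h-s\ge2(n+1-s)+r+3$ for $s\ge2$. It also gives assumption (ii) of Lemma \ref{lem:push}.

(1) We use an outer induction on $r$, starting from \eqref{eq:hv}. Write $\nu=(\nu',\lambda)$, and take $Z=X_{\nu'}(S)$ and $Y=X^0_{\nu',\lambda}=X_\nu$. Then (a) holds by induction on $r$. Let $v$ be bad. If $\lambda$ is non-zero on $\Ker\nu'\cap\Hb(S_v)$, then (c) is Lemma \ref{lem:push}. Otherwise $Y(S_v)=X_{\nu'}(S_v)$, whose $\Hr_n$ vanishes because $h-1\ge2n+(r-1)+3$.

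(2) Take $Z=X_\nu(S)$ and $Y=X^1_{\nu,\lambda}$. For every simplex $\sigma$ of $Z$ we have $L\subset\Hb(S_\sigma)$, so the hypotheses pass to $S_\sigma$ and the induction on $n$ applies. Condition (a) is part (1). Since $L$ is isotropic, it lies in $\Ker\nu\cap\Hb(S_v)$. Hence Lemma \ref{lem:push} gives (c). \qed

\section{Finite generation of the homology}\label{sec:finite}

\subsection{Statement}
Let $J$ be the augmentation ideal of the commutative Noetherian ring $R=\Z[U]$.

\begin{thm}\label{thm:finite}
Let $\K$ be $\K_g$, $\K_{g,\ast}$ or $\K_{g,1}$. For $g\ge4k+4$, the group $H_k(\K;\Z)$ is finitely generated and is annihilated by a power of $J$.
\end{thm}

Let $\phi:U\to\F_\ell$ be a non-zero homomorphism. Call an $R$-module $M$ \emph{$\phi$-local} if $u-1$ acts invertibly on $M$ for every $u\in U$ with $\phi(u)\ne0$. We regard $M$ as an $\I$-module through $\tau$. The theorem will be deduced from the following.

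\begin{prop}\label{prop:vanish}
If $M$ is $\phi$-local and $g\ge4k+4$, then $H_k(\I;M)=0$.
\end{prop}

\subsection{The case of a surface with a boundary}
We prove Proposition \ref{prop:vanish} for $S=\Sigma_{g,1}$ by induction on $k$. The case $k=0$ is clear, so let $k\ge1$. View $\phi$ as an alternating trilinear form on $\Hb(S)$, and let $\mu$ be the intersection form. We first choose an isotropic subspace $L$ of dimension at most $3$.

\smallskip
\emph{Case 1: $\phi(z_1,z_2,z_3)\ne0$ for some pairwise orthogonal $z_1,z_2,z_3$.} Let $L$ be their span.

\smallskip
\emph{Case 2: $\phi$ vanishes on all such triples.} Take a symplectic basis $a_i,b_i$, and let $x$ be a basis vector whose index differs from $i$ and $j$, where $i\ne j$. The triple $(x,a_i+a_j,b_i-b_j)$ shows that $\phi(x,a_i,b_i)=\phi(x,a_j,b_j)$. Call this common value $\lambda_0(x)$ and extend linearly. Comparing values on triples of basis vectors, we get
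\[\phi(x,y,z)=\lambda_0(x)\mu(y,z)+\lambda_0(y)\mu(z,x)+\lambda_0(z)\mu(x,y).\]
Hence $\phi$ is non-zero on every symplectic subspace of dimension $\ge4$ on which $\lambda_0$ is non-zero. Let $L$ be a line with $\lambda_0|_L\ne0$.

\smallskip
In both cases, $\phi$ is non-zero on every symplectic subspace of dimension $\ge4$ containing $L$. For a subsurface $T\subset S$ with one boundary component, let $\I(T)$ be its Torelli group.

\begin{lem}\label{lem:step}
Suppose that $T$ has genus $h\ge g-2$ and that $L\subset\Hb(T)$. Let $\lambda$ be a linear form on $\Hb(T)$ with $\lambda|_L\ne0$. Then $H_k(\I(T);M)$ is generated by the images of the groups $H_k(\I(T_v);M)$, where $v$ runs over the tethered tori in $T$ with $\Hb(v)\perp L$ and $\lambda|_{\Hb(v)}\ne0$.
\end{lem}

\begin{proof}
These $v$ span a complex $Y$ as in Proposition \ref{prop:acyclic}(2), with $r\le3$. Since $h\ge4k+2\ge2k+4$, we have $\Hr_j(Y)=0$ for $j\le k-1$. So the equivariant homology $H_k^{\I(T)}(Y;M)$ surjects onto $H_k(\I(T);M)$. An element of $\I(T)$ preserving a simplex fixes its vertices, because they span different subspaces in homology. We thus have the spectral sequence \cite[VII.7]{br}
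\[E^1_{p,q}=\bigoplus_\sigma H_q(\I(T_\sigma);M)\ \Longrightarrow\ H_{p+q}^{\I(T)}(Y;M),\]
where $\sigma$ runs over the orbits of $p$-simplices.

For $1\le p\le k$, the genus of $T_\sigma$ is at least $4k+1-p\ge4(k-p)+4$. Also $L\subset\Hb(T_\sigma)$, so the restriction of $\phi$ to $T_\sigma$ is non-zero. By induction $E^1_{p,k-p}=0$. Hence $E^1_{0,k}$ surjects onto $H_k(\I(T);M)$.
\end{proof}

We apply Lemma \ref{lem:step} three times in succession. Each time, the linear form may depend on the tori already removed.

In Case 1, first take $\lambda=\phi(\,\cdot\,,z_2,z_3)$. For each torus $v_1$ that occurs, choose $x_1\in\Hb(v_1)$ with $\phi(x_1,z_2,z_3)\ne0$. On its complement take $\lambda=\phi(x_1,\,\cdot\,,z_3)$, which is non-zero at $z_2$. For each torus $v_2$ that now occurs, choose $x_2\in\Hb(v_2)$ with $\phi(x_1,x_2,z_3)\ne0$. Finally take $\lambda=\phi(x_1,x_2,\,\cdot\,)$, which is non-zero at $z_3$. Each third torus carries a class $x_3$ with $\phi(x_1,x_2,x_3)\ne0$. In Case 2, take $\lambda=\lambda_0$ all three times.

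In either case, $H_k(\I(S);M)$ is generated by the images of maps
\[\iota_\ast:H_k(\I(T);M)\longrightarrow H_k(\I(S);M),\]
where $T$ has genus $g-3$ and $\phi$ is non-zero on $\Hb(T)^\perp$. There is a subsurface $T'$ of genus $3$ with one boundary component, disjoint from $T$, such that $\Hb(T')=\Hb(T)^\perp$. Choose $f\in\I(T')$ with $\phi(\tau(f))\ne0$.

Conjugation by $f$, combined with the action of $f$ on $M$, induces the identity of $H_k(\I(S);M)$. Since $f$ centralizes $\I(T)$, this gives $\iota_\ast\circ(\tau(f)-1)=0$. But $\tau(f)-1$ is an automorphism of the $\I(T)$-module $M$. Hence $\iota_\ast=0$, and $H_k(\I_{g,1};M)=0$.

\subsection{The cases of a pointed and a closed surface}
Let $1\to N\to G'\to G\to1$ be one of the extensions \eqref{eq:birman}. A $\phi$-local module $M$ for $G$ is local for the pull-back of $\phi$ to $G'$. The group $G$ acts trivially on the free abelian groups $H_q(N;\Z)$, so each $H_q(N;M)$ is a direct sum of copies of $M$.

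If $j$ is the least degree with $H_j(G;M)\ne0$, the Hochschild--Serre spectral sequence therefore gives $H_j(G';M)\cong H_j(G;M)$. So the vanishing passes from $\I_{g,1}$ to $\I_{g,\ast}$, and then to $\I_g$. This proves Proposition \ref{prop:vanish}.

\subsection{Proof of Theorem \ref{thm:finite}}
Put $V=H_k(\K;\Z)=H_k(\I;R)$. By induction we may assume that $H_q(\K;\Z)$ is finitely generated for $q<k$.

Let $\fp$ be a prime ideal of $R$ not containing $J$. The elements $u\in U$ with $u-1\in\fp$ form a proper subgroup, which lies in the kernel of some non-zero $\phi:U\to\F_\ell$. The module $R_\fp$ is $\phi$-local, so $V_\fp=H_k(\I;R_\fp)=0$. It follows that each element of $V$ is annihilated by some power of $J$.

To make this power uniform, consider $\Gamma=\M/\K$. Both $\M$ and $\Gamma$ are of type $FP_\infty$, the latter as an extension of $Sp(2g,\Z)$ by $U$. Take a resolution of $\Z$ by finitely generated free $\Z[\M]$-modules. Its $\K$-coinvariants form a complex $C_\ast$ of finitely generated free $\Z[\Gamma]$-modules with homology $H_\ast(\K;\Z)$. A $\Z[\Gamma]$-module which is finitely generated over $\Z$ is of type $FP_\infty$, and this property satisfies the two-out-of-three rule. Applying the rule to the sequences of cycles and boundaries
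\[0\to B_q\to Z_q\to H_q(\K;\Z)\to0,\qquad 0\to Z_{q+1}\to C_{q+1}\to B_q\to0\]
for $q=0,\ldots,k-1$, we find that $Z_k$ is of type $FP_\infty$. So $V$ is finitely generated over $\Z[\Gamma]$. Some $J^m$ annihilates a finite generating set. Since $J^m$ is invariant under conjugation by $\Gamma$, we get $J^mV=0$.

Now consider the spectral sequence $H_p(U;H_q(\K;\Z))\Rightarrow H_{p+q}(\I;\Z)$. Its terms with $q<k$ are finitely generated, and so is $E^\infty_{0,k}$ by Theorem \ref{thm:torelli}(1). Hence $E^2_{0,k}=V/JV$ is finitely generated. Each $J^iV/J^{i+1}V$ is a quotient of $U^{\otimes i}\otimes V/JV$, and the theorem follows. \qed

\section{An upper bound of the weights}\label{sec:weights}

\subsection{Statement and two lemmas}

\begin{prop}\label{prop:weights}
Let $g\ge6$. If $6k<w\le g/3$, then $H^k(\fk)_w=0$.
\end{prop}

By \eqref{eq:kn}, the same then holds for $\fn$.

Let $\theta_j\in\Lambda$ and $s_j\in P$ be the generators given by one basis of $(U\otimes\Q)^\ast$. For a differential graded $\Lambda$-module $E$, let $E[P]$ denote $E\otimes P$ with the differential $d_E+\sum_j\theta_j\,\partial/\partial s_j$.

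\begin{lem}\label{lem:koszul}\
\begin{enumerate}
\item If a map $E\to E'$ is an isomorphism on cohomology in degrees $\le n+1$, then $E[P]\to E'[P]$ is one in degrees $\le n$. If it preserves weights and is a quasi-isomorphism in weights $\le W$, then so is $E[P]\to E'[P]$.
\item Suppose that $E=\Lambda\otimes F$, where $F$ has non-negative weights and $d_E$ preserves the total weight. Then evaluation of polynomials at $0$ gives a quasi-isomorphism $E[P]\to E/\Lambda^{>0}E=F$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), filter the mapping cone by the polynomial degree. The graded pieces are sums of copies of the cone of $E\to E'$, with weights shifted upwards. For (2), filter by the weight of $F$. The graded pieces are $\Lambda[P]\otimes F_w$, and $\Lambda[P]$ is the polynomial de Rham complex, whose cohomology is $\Q$.
\end{proof}

For a finite graph $G$, let $\E(G)$ be the exterior algebra on its vertices modulo the products of two adjacent distinct vertices. Give it the differential which multiplies by the sum of all vertices. Up to a shift, this is the augmented cochain complex of the independence complex of $G$. The next lemma is well known, and the argument is that of Meshulam \cite{me}.

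\begin{lem}\label{lem:indep}
If $G$ has more than $6k$ vertices, each with at most three neighbors, then $H^k(\E(G))=0$.
\end{lem}

\begin{proof}
We may assume that $k\ge0$ and that $G$ is simple, and we use induction on the number of edges. If there is no edge, $\E(G)$ is acyclic. For an edge $uv$, the kernel of $\E(G-uv)\to\E(G)$ is $uv\cdot\E(G')$, where $G'$ is obtained by deleting $u$, $v$ and their neighbors. At most six vertices are deleted. So both ends of the exact sequence
\[H^k(\E(G-uv))\longrightarrow H^k(\E(G))\longrightarrow H^{k-1}(\E(G'))\]
vanish.
\end{proof}

\subsection{The case of a surface with a boundary}\label{subsec:weightsbd}
By Theorem \ref{thm:koszul} and Lemma \ref{lem:koszul}, the maps
\[C^\ast(\fk)\longleftarrow C^\ast(\ft)[P]\longrightarrow A[P]\]
are quasi-isomorphisms in weights $\le g/3$. It therefore suffices to show that $(A[P]_w\otimes\Hq^{\otimes3w})^{Sp}$ has no cohomology in degree $k$. By Section \ref{subsec:graphs}, this complex is spanned by graphs with $w$ trivalent vertices, modulo (IH) and ($\Theta$). The degree is the number of black vertices. The differential is the signed sum of all ways of turning one white vertex black.

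Consider the components of the subgraph spanned by the black vertices. Define the \emph{excess} to be the number of black vertices minus the number of these components. The relations are homogeneous for the excess, and the differential does not decrease it. The part $d_0$ which preserves it turns black only those white vertices that have no black neighbor. It is enough to prove the vanishing for $d_0$.

Let the \emph{core} be the union of the black components with at least two vertices. Call a trivalent vertex \emph{free} if it is neither in the core nor adjacent to it. The relations involve only the core, while $d_0$ changes only the colors of free vertices.

Define the \emph{shape} of a graph by collapsing each component of the core to a vertex labeled by its size, and forgetting the colors of the free vertices. The complex with differential $d_0$ is a direct sum over shapes. Fix a shape $\Delta$, let $c$ be the number of vertices in the core, and let $G$ be the subgraph spanned by the free vertices. The black free vertices may form any set of pairwise non-adjacent vertices of $G$. So the summand of $\Delta$ is
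\[\bigl(Q_\Delta\otimes\E(G)\bigr)_{\Aut\Delta}.\]
Here $Q_\Delta$ is the span of the possible cores modulo the relations, twisted by a sign character. It lies in degree $c$ and has zero differential.

A component of the core with $s\ge2$ vertices has at most $3s-2(s-1)\le2s$ neighbors. Hence $G$ has at least $w-3c>6(k-c)$ vertices, and $H^{k-c}(\E(G))=0$ by Lemma \ref{lem:indep}. Taking coinvariants of a finite group is exact over $\Q$. This proves Proposition \ref{prop:weights} for $\fk_{g,1}$.

\subsection{The cases of a pointed and a closed surface}
The central $\Q$ of Theorem \ref{thm:hain}(3) lies in the lowest weight of $\fk_{g,1}$. Thus $\fk_{g,1}\cong\Q\times\fk_{g,\ast}$, which settles the pointed case.

Let $\fk'\subset\ft_{g,\ast}$ be the inverse image of $\fk_g$. The quotient $\fk'/\fk_{g,\ast}$ is $\Hq$ in weight $1$. So $H^k(\fk')_w$ is built from subquotients of the spaces $\wedge^p\Hq\otimes H^{k-p}(\fk_{g,\ast})_{w-p}$, and these vanish for $6k<w\le g/3$.

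The kernel of $\fk'\to\fk_g$ is $\mathcal L_g$. The restriction $H^\ast(\fk')\to H^\ast(\mathcal L_g)$ is onto in degree $1$, and hence in all degrees. By the Leray--Hirsch theorem, $H^\ast(\fk_g)$ injects into $H^\ast(\fk')$. This completes the proof of Proposition \ref{prop:weights}.

\section{Computation of the rational cohomology}\label{sec:ring}

\subsection{Statement}

\begin{thm}\label{thm:ring}
Let $\K$ be $\K_g$, $\K_{g,\ast}$ or $\K_{g,1}$. For $n\ge1$ and $g\ge18n+3$, there is a ring homomorphism
\[\Hst^\ast(\fn)\otimes\wedge(d_i\,;\ 4i-3\le n)\longrightarrow H^\ast(\K;\Q)\]
which is an isomorphism in degrees $\le n$. It sends $d_i$ to Morita's class, and on $\fm(2)^\ast$ it is dual to the second Johnson homomorphism.
\end{thm}

The homomorphism depends on a choice of the isomorphism in Theorem \ref{thm:hain}(1). It is not asserted to be $\M$-equivariant, and Young diagrams below refer to the action on its source.

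Throughout this section we put $W=6n+1$, so that $W\le g/3$. For each $i\ge2$ with $4i-2\le W$, we introduce a variable $y_i$ of degree $4i-3$ and weight $4i-2$, with $dy_i=c_i$.

\subsection{A model for the Torelli group}
Let $B=A\otimes\wedge(y_i)$ be the Koszul complex of these $c_i$, and let $\overline A=A/(c_i)$.

\begin{lem}\label{lem:model}
The projection $B\to\overline A$ is a quasi-isomorphism in weights $\le W$. The map $\overline A\to H^\ast(\I;\Q)$ is an isomorphism in degrees $\le n+1$.
\end{lem}

\begin{proof}
\emph{A surface with a boundary.} Here $c_i$ is a non-zero multiple of $\kappa_{2i-1}$. Splitting off the components without legs shows that, for $m\le3W$, the space $(A_{g,1}\otimes\Hq^{\otimes m})^{Sp}$ agrees in weights $\le W$ with a free module over $\Q[\kappa_2,\kappa_3,\ldots]$. So the $c_i$ form a regular sequence in these weights, which is the first assertion. The second is Theorem \ref{thm:torelli}(2), as $n+1\le(g-4)/4$.

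\emph{A pointed surface.} Let $e\in A^2_{g,\ast}$ be the class of the central extension $\ft_{g,1}\to\ft_{g,\ast}$. The Gysin sequence and Theorem \ref{thm:koszul} show that
\begin{equation}\label{eq:gysin}
0\longrightarrow A_{g,\ast}\xrightarrow{\ e\ }A_{g,\ast}\longrightarrow A_{g,1}\longrightarrow0
\end{equation}
is exact in weights $\le W$. By the resulting long exact sequence, multiplication by $e$ is onto on the higher Koszul homology of $A_{g,\ast}$ in these weights. That homology therefore vanishes, by induction on the weight. The same long exact sequence shows that \eqref{eq:gysin} stays exact with $\overline A$ in place of $A$.

The restriction $H^j(\I_{g,\ast};\Q)\to H^j(\I_{g,1};\Q)$ is onto for $j\le n+1$, since the target is a quotient of $\Lambda^j$. So the Gysin sequence of the groups breaks into short exact sequences in these degrees. The image of $e$ in $H^2(\I_{g,\ast};\Q)$ is non-zero and vanishes on $\I_{g,1}$, so it is a non-zero multiple of the Euler class. The second assertion now follows from the five lemma, by induction on the degree.

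\emph{A closed surface.} Choose homogeneous elements of $\Lambda_{g,\ast}$ which restrict to a basis of $H^\ast(\pi_1\Sigma_g;\Q)=H^\ast(\mathcal L_g)$. By the Leray--Hirsch theorem, they form a basis of $H^\ast(\I_{g,\ast};\Q)$ over $H^\ast(\I_g;\Q)$, and of $H^\ast(\ft_{g,\ast})$ over $H^\ast(\ft_g)$. Their weights equal their degrees, so they also form a basis of $A_{g,\ast}$ over $A_g$. Since the $c_i$ lie in $\Lambda_g$, the two maps for the pointed surface are obtained from those for the closed surface by tensoring with $H^\ast(\Sigma_g;\Q)$. Both assertions follow.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ring}}
For a group $G$, let $\Omega(G)$ be Sullivan's algebra of rational polynomial forms on the nerve of $G$ \cite{su}. Choose a quasi-isomorphism $\Lambda\to\Omega(U)$ inducing the identity on cohomology. By Theorem \ref{thm:hain}(1), its pull-back to $\I$ extends to a $1$-minimal model $C^\ast(\ft)\to\Omega(\I)$. Since the $c_i$ become exact, this extends further to
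\[\rho:D=C^\ast(\ft)\otimes\wedge(y_i)\longrightarrow\Omega(\I).\]
Restriction to $\K$ kills $\Lambda^{>0}$. So $\rho$ induces a map of differential graded algebras
\[\bar\rho:F=C^\ast(\fk)\otimes\wedge(y_i)\longrightarrow\Omega(\K),\]
where now $dy_i=0$. By Proposition \ref{prop:weights},
\begin{equation}\label{eq:gap}
H^k(F)_w=0\qquad\text{for }6k<w\le W .
\end{equation}

Theorem \ref{thm:koszul} gives no control over $D$ in large weights. We therefore replace $D=\Lambda\otimes F$ by the differential submodule $E=\Lambda\otimes F_{\le W}$, where $F_{\le W}$ is the part of weight at most $W$. Consider the commutative diagram
\[\begin{CD}
E[P] @>{\rho}>> \Omega(\I)[P]\\
@VVV @VVV\\
F_{\le W} @>{\bar\rho}>> \Omega(\K),
\end{CD}\]
in which the vertical maps evaluate polynomials at $0$. The left map is a quasi-isomorphism by Lemma \ref{lem:koszul}(2). We show that the top and right maps are isomorphisms on cohomology in degrees $\le n$.

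\smallskip
\emph{The top map.} Filter $E$ by the weight of $F$. Then $H^j(E)$ is built from subquotients of the spaces $\Lambda^p\otimes H^{j-p}(F_{\le W})$. For $j\le n+1$, all their weights are at most $W$. This is clear for $p=0$, and for $p\ge1$ the weights are at most $p+6(j-p)\le6n+1$ by \eqref{eq:gap}.

In weights $\le W$, the complex $E$ coincides with $D$, which is quasi-isomorphic to $B$ by Theorem \ref{thm:koszul}. By Lemma \ref{lem:model}, $\rho$ thus induces
\[H^j(E)=\overline A^{\,j}\cong H^j(\I;\Q)\qquad(j\le n+1).\]
Now apply Lemma \ref{lem:koszul}(1).

\smallskip
\emph{The right map.} Let $U$ act on $P$ by translations, and let $P_m$ be the space of polynomials of degree $\le m$. The subcomplex $\Omega(\I)\otimes P_m$ is the de Rham complex of the unipotent local system $P_m$. So the right map induces
\begin{equation}\label{eq:edge}
\varinjlim_mH^\ast(\I;P_m)\longrightarrow H^\ast(\K;\Q),
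\end{equation}
given by restriction and evaluation at $0$. The limit of the Hochschild--Serre spectral sequences converges to the source and has $E_2^{p,q}=H^p(U;H^q(\K;\Q)\otimes P)$.

The difference operator on $\Q[s]$ is onto with kernel $\Q$. By the K\"unneth formula, $H^\ast(U;P)$ is $\Q$ in degree $0$ and vanishes otherwise. Let $V$ be a finite dimensional unipotent $U$-module. By induction on $\dim V$, we get $H^p(U;V\otimes P)=0$ for $p>0$, and evaluation at $0$ identifies $H^0(U;V\otimes P)$ with $V$. Theorem \ref{thm:finite} allows us to take $V=H^q(\K;\Q)$ for $q\le n$. Hence \eqref{eq:edge} is an isomorphism in degrees $\le n$.

\smallskip
It follows that $\bar\rho$ induces $H^k(F_{\le W})\cong H^k(\K;\Q)$ for $k\le n$. By \eqref{eq:kn} and Proposition \ref{prop:weights}, the left side is the degree $k$ part of $\Hst^\ast(\fn)\otimes\wedge(d_1,y_2,y_3,\ldots)$. The identification is multiplicative because $\bar\rho$ is.

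It remains to identify the generators. By the construction of the $1$-minimal model, $\bar\rho$ on $\ft(2)^\ast$ is dual to the natural map $\K\to\ft(2)$. This accounts for $\fm(2)^\ast$ and $d_1$. For $i\ge2$ with $4i-3\le n$, the class of $\bar\rho(y_i)$ satisfies \eqref{eq:trans}, so it differs from $d_i$ by the restriction of a class of $\I$. By Lemma \ref{lem:model}, such a class comes from $\Lambda^{>0}$ and restricts to zero on $\K$. \qed

\subsection{Cup products from the second Johnson homomorphism}

\begin{thm}\label{thm:cup}
Let $n\ge2$ and $g\ge18n+3$. In all three cases, the kernel of $\cup^n:\wedge^n\fm(2)^\ast\to H^n(\K;\Q)$ is
\[(\Ker\cup^2)\wedge\bigl(\wedge^{n-2}\fm(2)^\ast\bigr).\]
\end{thm}

By \cite{sa}, $\Ker\cup^2$ is given by \eqref{eq:sakasai} for $\K_g$, and is isomorphic to
\[[42]+[31^3]+2[31]+[2^3]+[21^2]+2[2]\]
for $\K_{g,\ast}$ and $\K_{g,1}$.

\begin{proof}
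By Theorem \ref{thm:ring}, $\Ker\cup^n$ is the space of coboundaries in $C^n(\fn)_{2n}=\wedge^n\fm(2)^\ast$. We have
\[C^{n-1}(\fn)_{2n}=\bigl(\fm(4)^\ast\otimes\wedge^{n-2}\fm(2)^\ast\bigr)\oplus\bigl(\wedge^2\fm(3)^\ast\otimes\wedge^{n-3}\fm(2)^\ast\bigr),\]
and the differential of $C^\ast(\fn)$ vanishes on $\fm(2)^\ast$ and $\fm(3)^\ast$. So the coboundaries are $d\,\fm(4)^\ast\wedge(\wedge^{n-2}\fm(2)^\ast)$. The case $n=2$ shows that $d\,\fm(4)^\ast=\Ker\cup^2$.
\end{proof}

\begin{remark}\label{rem:sharp}
None of the three theorems extends to all degrees. Since $H_{2g-3}(\K_g;\Z)$ has infinite rank \cite{ga1}, the conclusions of Theorems \ref{thm:finite} and \ref{thm:ring} fail in degree $2g-3$.

The conclusion of Theorem \ref{thm:cup} fails for $\K_g$ when $g\ge4$ and $n=2g-2$. To see this, let $\mathfrak a\subset\fm_g(2)=[2^2]$ be spanned by the trees labeled by a fixed Lagrangian subspace of $\Hq$ (see \cite[\S2.4]{sa}). It has dimension $g^2(g^2-1)/12\ge n$, and the bracket vanishes on it. By \cite{sa}, $\Ker\cup^2=d\,\fm_g(4)^\ast$, so the ideal it generates restricts to zero on $\wedge^n\mathfrak a\ne0$. That ideal is thus proper in degree $n$. But $\cup^n=0$, since $n$ exceeds the cohomological dimension of $\K_g$.
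\end{remark}

\section{The case of degree two}\label{sec:two}

Sakasai \cite{sa} showed that $\fm(4)=[\fm(2),\fm(2)]$. Since $\fm$ is generated in weight $1$ and $[\fn,\fn]$ is an ideal of $\fm$, it follows that $[\fn,\fn]=\bigoplus_{w\ge4}\fm(w)$. Hence $H^1(\fn)=\fm(2)^\ast\oplus\fm(3)^\ast$, which is $[2^2]+[31^2]$ for a closed surface. For $n=1$, Theorem \ref{thm:ring} thus agrees with \cite{dhp,mss}. For $n=2$ we obtain the following.

\begin{thm}\label{thm:two}
Let $g\ge39$.
\begin{enumerate}
\item We have
\begin{align*}
H^2(\K_g;\Q)\cong\ & d_1\cdot\bigl([2^2]+[31^2]\bigr)+\bigl([431]+[32^21]+[321]+[21^2]\bigr)\\
&+\bigl([2^2]\otimes[31^2]\bigr)/\fm_g(5)^\ast+\bigoplus_{w=6}^{12}H^2(\fn_g)_w .
\end{align*}
\item In all three cases, the kernel of $\wedge^2H^1(\K;\Q)\to H^2(\K;\Q)$ is dual to
\[\fm(4)\oplus\fm(5)\oplus\bigl(\fm(6)/[\fm(2),\fm(4)]\bigr).\]
\item $H^2(\K_{g,1};\Q)$ is not spanned by cup products of classes of degree one.
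\end{enumerate}
\end{thm}

\begin{proof}
In weights $4$ and $5$ there are no $3$-cochains. So $H^2(\fn)_4$ and $H^2(\fn)_5$ are the cokernels of the injections
\[\fm(4)^\ast\to\wedge^2\fm(2)^\ast,\qquad \fm(5)^\ast\to\fm(2)^\ast\otimes\fm(3)^\ast .\]
The first cokernel is computed in \cite{sa}. In weight $6$, the coboundary of an element of $\fm(6)^\ast$ lies in $\wedge^2\fm(3)^\ast$ exactly when that element vanishes on $[\fm(2),\fm(4)]$. With Theorem \ref{thm:ring}, this proves (1) and (2).

Products of two classes of degree one have weight at most $6$. For (3) it therefore suffices to show that $H^2(\fk_{g,1})_7\ne0$. We use the complex $(A[P]_7\otimes\wedge^5\Hq)^{Sp}$, which is spanned by graphs with five unnumbered legs. Let $\xi$ be the graph with two black vertices $v,v'$ joined by the three paths
\[v-y-v',\qquad v-x_1-x_1'-v',\qquad v-x_2-x_2'-v',\]
where the five inner vertices are white and carry one leg each.

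By (IH), a black tree is symmetric in its outgoing edges. If $y$ is turned black, the resulting element thus has a symmetry exchanging $x_1$ and $x_1'$. If $x_1$ is turned black, it has a symmetry exchanging $x_1'$ and $y$. Each symmetry is a transposition of white vertices, so both terms vanish. The other three terms are like the second. Hence $d\xi=0$.

To see that $\xi$ is not a coboundary, pass to the quotient complex in which graphs of positive excess are zero. There $\xi$ lies in the summand given by the coinvariants of $\E(G)$, twisted by a sign, where $G$ is spanned by the seven trivalent vertices. It corresponds to the cocycle $vv'$.

The automorphisms are generated by the exchange of the two long paths and the reflection exchanging $v$ and $v'$. Both permute the white vertices of $\xi$ evenly, so this cocycle is invariant for the twisted action. It remains to check that $vv'$ is non-zero in $H^2(\E(G))$. The vertices $v,x_1,x_2',v'$ span two disjoint edges. The complex $\E$ of this subgraph is the tensor product of the complexes of the two edges, and $v$ and $v'$ generate their first cohomology groups. So $vv'$ restricts to a non-zero class.
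\end{proof}

\begin{remark}
The terms of weight $6\le w\le12$ in Theorem \ref{thm:two}(1) are the cohomology groups of explicit finite dimensional complexes, and some of them may vanish. We have not decomposed them into irreducible representations. In particular, we do not know whether (3) also holds for a closed surface.
\end{remark}

\end{document}
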